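\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,enumerate,hyperref}

\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremX}{Theorem}
\renewcommand{\thetheoremX}{\Alph{theoremX}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand\k{\mathbf{k}}
\renewcommand\O{\operatorname{O}}
\newcommand\Z{\mathbb{Z}}
\newcommand\F{\mathbb{F}}
\newcommand\SO{\operatorname{SO}}
\newcommand\Sp{\operatorname{Sp}}
\newcommand\GL{\operatorname{GL}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Tor{\operatorname{Tor}}
\newcommand\Pf{\operatorname{Pf}}
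\newcommand\Cl{\operatorname{Cl}}
\newcommand\tr{\operatorname{tr}}
\newcommand\id{\operatorname{id}}
\newcommand\Gr{\mathrm{Gr}}
\newcommand\Fl{\mathrm{Fl}}
\newcommand\ot{\otimes}
\newcommand\sm{\smallsetminus}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cO{\mathcal{O}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cS{\mathcal{S}}
\newcommand\tP{\widetilde{P}}

\title[Orthogonal invariants over arbitrary rings]{The Brauer category and the invariants of orthogonal groups over arbitrary rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 13A50, 20G05; Secondary 15A66, 14M12, 18M05}
\keywords{First fundamental theorem, Orthogonal groups, Characteristic two, Clifford algebra, Brauer category, Schur--Weyl duality}

\begin{document}

\begin{abstract}
We prove the first fundamental theorem of invariant theory for the orthogonal and special orthogonal groups over an arbitrary commutative ring. The new case is that of characteristic two, where inner products and determinants are known not to suffice. We show that the missing invariants are the traces of products of vectors in the spin and half-spin representations. In characteristic two we also determine all relations among the generators for $\O_{2m}$ and $\SO_{2m+1}$.

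As an application, we extend Brauer's description of the equivariant maps between tensor spaces to every commutative ring. These maps are spanned by Brauer diagrams and by Brauer diagrams with a single additional vertex.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

The \emph{first fundamental theorem} of Weyl \cite{Weyl} says that, in characteristic $0$, every orthogonal invariant of a family of vectors is a polynomial in their inner products. For the special orthogonal group one adds the determinants. The multilinear part of the first statement is Brauer's theorem \cite{Brauer} that the equivariant maps between tensor powers of the standard representation are spanned by Brauer diagrams. In the language of Lehrer--Zhang \cite{LZ}, the functor from the Brauer category to representations is full.

De Concini and Procesi \cite{DP} proved the fundamental theorems for the general linear and symplectic groups in every characteristic, and for the orthogonal groups in characteristic different from $2$; see also Richman \cite{Richman}. The corresponding forms of Schur--Weyl duality are due to Dipper--Doty--Hu \cite{DDH} and Doty--Hu \cite{DH}, and the orthogonal case again excludes the prime $2$. The Brauer category itself is defined over any commutative ring, and Habiro and Katada \cite{HK} have recently studied its structure in this generality. Their applications to tensor spaces are over fields of characteristic $0$.

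The restriction on the characteristic cannot be dropped. Domokos and Frenkel \cite{DF1,DF2} studied the orthogonal group of a quadratic form in characteristic $2$. They described the rational invariants and the invariants of at most $n$ vectors in dimension $n$. They also showed that, when the number of vectors is unrestricted, there are indecomposable multilinear invariants of arbitrarily large degree. To our knowledge, no system of generators has been known for general $n$, either in characteristic $2$ or over $\Z$.

In this paper we find such a system, compute its relations, and deduce the form that Brauer's theorem takes over an arbitrary ring.

\subsection*{The first fundamental theorem}

Let $\k$ be a commutative ring and $m\ge1$. Let $V=V_n$ be the split quadratic module of rank $n=2m$ or $n=2m+1$ over $\k$, with quadratic form $q$ and polar form
\[
b(v,w)=q(v+w)-q(v)-q(w).
\]
The spin module $S=S^+\oplus S^-$ has rank $2^m$, and carries operators $\gamma(v)$, $v\in V$, with $\gamma(v)^2=q(v)$; see Section~\ref{sec:traces}. We consider the following polynomial functions of $(v_1,\dots,v_d)\in V^d$:
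\[
q_i=q(v_i),\qquad b_{ij}=b(v_i,v_j),\qquad
t_I=\tr\bigl(\gamma(v_{i_1})\cdots\gamma(v_{i_s})\bigr),
\]
where $I=\{i_1<\dots<i_s\}\subset[d]=\{1,\dots,d\}$. If $n$ and $s$ are even, then $t_I^+$ denotes the trace of the same operator on $S^+$. Let $P\subset\k[V^d]$ be the subalgebra generated by the $q_i$ and $b_{ij}$.

\begin{theoremX}\label{thmA}
The following hold over every commutative ring $\k$.
\begin{enumerate}
\item For $n=2m$ and for $n=2m+1$,
\[
\k[V^d]^{\O(V)}=P+\sum_{|I|>2m,\ |I|\text{ even}}P\,t_I .
\]
\item For $n=2m+1$,
\[
\k[V^d]^{\SO(V)}=P+\sum_{|I|>2m}P\,t_I .
\]
\item For $n=2m$,
\[
\k[V^d]^{\SO(V)}=P+\sum_{|I|\ge2m,\ |I|\text{ even}}P\,t_I^+ .
\]
\end{enumerate}
\end{theoremX}

For $|I|=2r$, let $\Pf_I$ be the Pfaffian of the skew-symmetric matrix whose entries above the diagonal are the $b_{ij}$ with $i,j\in I$. Over $\Z$ we have $t_I=2^{m-r}\Pf_I$. Thus $\Z[V^d]^{\O(V)}$ is generated by the $q_i$, the $b_{ij}$ and the divided Pfaffians
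\[
\Pf_I/2^{\,r-m},\qquad |I|=2r>2m .
\]
The divisibility of these Pfaffians by powers of $2$ is the basis of the constructions in \cite{DF2}. What is new in Theorem~\ref{thmA} is that there are no further invariants.

\subsection*{The second fundamental theorem}

Suppose that $\k$ is a field of characteristic $2$. Let $\tP$ be the polynomial ring in variables $q_i$ and $b_{ij}=b_{ji}$, $i\ne j$, and set $b_{ii}=0$. The \emph{generic Clifford algebra} is the $\tP$-algebra generated by $x_1,\dots,x_d$ subject to $x_i^2=q_i$ and $x_ix_j+x_jx_i=b_{ij}$. The increasing products $x_I$, $I\subset[d]$, form a basis of it. Take variables $T_I$ for $|I|>2m$, and set $T_I=\Pf_I$ for $|I|=2m$ and $T_I=0$ for $|I|<2m$. Let $T$ be the $\tP$-linear map with $T(x_I)=T_I$.

\begin{theoremX}\label{thmB}
Let $\k$ be a field of characteristic $2$.
\begin{enumerate}
\item The kernel of the surjection $\tP[T_I:|I|>2m]\to\k[V_{2m+1}^d]^{\SO(V_{2m+1})}$, $T_I\mapsto t_I$, is generated by the elements
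\begin{align}
&\sum_{j\in I}b_{ij}\,T_{I\sm j} &&(i\in[d],\ |I|>2m),\tag{R1}\\
&\sum_{J\subset I,\ |J|=2a}\Pf_J\,T_{I\sm J} &&(a\ge1,\ |I|\ge2m+2a),\tag{R2}\\
&T_IT_{I'}-\sum_{J\subset I,\ |J|=2m}\Pf_J\,T(x_{I\sm J}\,x_{I'}) &&(|I|,|I'|>2m).\tag{R3}
\end{align}
\item The algebra $\k[V_{2m}^d]^{\O(V_{2m})}$ is the quotient of the algebra in (1) by the ideal generated by the $t_I$ with $|I|$ odd.
\item The functions $q_i$, $b_{ij}$ $(i<j)$ and $t_I$ occurring in Theorem~\ref{thmA}(1) or (2) form a minimal system of algebra generators.
\end{enumerate}
\end{theoremX}

We do not give a presentation for $\SO(V_{2m})$.

\subsection*{Applications to tensor spaces}

Let $V=V_{2m}$, over any commutative ring $\k$. The form $b$ is then perfect, and the Brauer category $B=B^{\k,2m}$ acts on the tensor powers of $V$ through a functor $F^V$. A \emph{Brauer diagram with a vertex} is a diagram in which one set $I$ of endpoints, with $|I|$ even and $|I|>2m$, is joined to a common vertex, while the other endpoints are joined in pairs. It defines a map between tensor spaces, the vertex being evaluated by $t_I$.

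\begin{theoremX}\label{thmC}
Let $V=V_{2m}$, and let $p,p'\ge0$ with $p+p'$ even.
\begin{enumerate}
\item The module $\Hom_{\O(V)}(V^{\ot p},V^{\ot p'})$ is spanned by Brauer diagrams and Brauer diagrams with a vertex. It is free, and its formation commutes with change of the ring $\k$.
\item The map $F^V:B(p,p')\to\Hom_{\O(V)}(V^{\ot p},V^{\ot p'})$ is surjective if and only if $2$ is invertible in $\k$ or $p+p'\le2m$.
\end{enumerate}
\end{theoremX}

\begin{remark}
The proofs start from rank $2m+1$ in characteristic $2$, where the polar form has a radical and induces a symplectic form on the quotient. We realize the invariants as the functions on a smooth variety $Z$, built from a central subalgebra of a sheaf of Clifford algebras. The invariants in rank $2m$ are the functions on a subvariety of $Z$ cut out by a regular section, and a vanishing theorem shows that they all extend to $Z$.

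The use of bundles over Grassmannians to study rank varieties goes back to Kempf \cite{Kempf}; see \cite{Weyman}. The relations (R2) are similar to the extra syzygies of Pfaffians in characteristic $2$ found by Kurano \cite{Kurano}.
\end{remark}

\subsection*{Organization}
Section~\ref{sec:traces} introduces the traces and reduces Theorem~\ref{thmA} to characteristic $2$. Section~\ref{sec:bundles} contains the vanishing theorem. In Section~\ref{sec:Z}, we construct $Z$ and compute its functions. Theorems~\ref{thmA}, \ref{thmB} and \ref{thmC} are proved in Sections~\ref{sec:FFT}, \ref{sec:SFT} and \ref{sec:tensor}, respectively.

\subsection*{Conventions}
Invariants are taken in the sense of group schemes. For a smooth group over an algebraically closed field, they are the invariants of the group of rational points. In Sections~\ref{sec:bundles}--\ref{sec:SFT}, $\k$ is an algebraically closed field of characteristic $2$, and we assume $d>2m$. The last assumption is harmless: all our statements are multigraded, so the case of $d$ vectors follows from that of any larger number.

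\section{Spinor traces}\label{sec:traces}

We collect the basic properties of the traces, and show that it is enough to prove Theorem~\ref{thmA} over $\overline{\F}_2$.

\subsection{Split orthogonal groups}

The module $V_{2m}$ has a basis $e_1,f_1,\dots,e_m,f_m$, and $V_{2m+1}=V_{2m}\oplus\k e_0$. The quadratic form is
\[
q\Bigl(\zeta e_0+\sum_a(\xi_ae_a+\eta_af_a)\Bigr)=\zeta^2+\sum_a\xi_a\eta_a .
\]
Let $\O(V)$ be its group scheme of isometries. We use the following standard facts \cite[Appendix C]{Conrad}. The group $\SO(V)$ is smooth over $\Z$ with connected fibres. If $n$ is odd, then $\O(V)=\SO(V)\times\mu_2$, where $\mu_2$ acts by scalars. If $n$ is even, then $\O(V)=\SO(V)\rtimes\{1,\rho\}$, where $\rho$ interchanges $e_1$ and $f_1$ and fixes the other basis vectors. In particular, all these groups are flat over $\Z$.

\subsection{The traces}

Let $S=\bigwedge(\k^m)$, with even part $S^+$ and odd part $S^-$. Let $\gamma(e_a)$ be exterior multiplication by the $a$th basis vector, $\gamma(f_a)$ contraction with the $a$th dual basis vector, and $\gamma(e_0)=\pm1$ on $S^\pm$. Then $\gamma(v)^2=q(v)$, so $\gamma$ extends to a representation of the Clifford algebra $\Cl(V)$. Put
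\[
t(v_1,\dots,v_s)=\tr(\gamma(v_1)\cdots\gamma(v_s)).
\]
For $n$ and $s$ even, let $t^+(v_1,\dots,v_s)$ be the trace on $S^+$. The following facts are classical.

\begin{lemma}\label{lem:traces}
Over $\Z$ we have the following.
\begin{enumerate}
\item If $|I|=2r$, then $t_I=2^{m-r}\Pf_I$.
\item Let $|I|$ be odd. If $n$ is even or $|I|<n$, then $t_I=0$. If $|I|=n$, then $t_I=\pm\det(v_i)_{i\in I}$.
\item Let $n$ be even. If $|I|=n$, then $2t_I^+=\Pf_I\pm\det(v_i)_{i\in I}$. For odd $s$,
\[
t(v_0,\dots,v_s)=\sum_{j=1}^s(-1)^{j-1}b(v_0,v_j)\,t^+(v_1,\dots,\widehat{v_j},\dots,v_s).
\]
\item The functions $t_I$ and $t_I^+$ are $\SO(V)$-invariant, and $t_I$ is $\O(V)$-invariant if $|I|$ is even. For even $n$ we have $t_I^+\circ\rho=t_I-t_I^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
By flatness, we may work over $\mathbb C$. For odd $s$, the Clifford relations give
\[
v_0\,v_1\cdots v_s+v_1\cdots v_s\,v_0=\sum_{j=1}^s(-1)^{j-1}b(v_0,v_j)\,v_1\cdots\widehat{v_j}\cdots v_s .
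\]
Its trace on $S$ gives (1) by induction, starting from $t_\emptyset=2^m$. Its trace on $S^+$ gives the last formula in (3).

For even $n$, an odd product interchanges $S^+$ and $S^-$ and so has trace zero. Now choose an orthogonal basis of $V$, and consider products of distinct basis vectors whose length has the parity of $n$. On these, $t$ (for $n$ odd) and $2t^+-t$ (for $n$ even) vanish unless all $n$ basis vectors occur. Hence they vanish on all products of fewer than $n$ vectors of that parity, and are alternating on products of $n$ vectors. The constants in (2) and (3) are $\pm1$ because $\gamma(e_1f_1\cdots e_mf_m)$ is an idempotent of rank one.

Finally, an element of $\SO(V)$ acts on the operators $\gamma(v)$ by conjugation with a lift to the spin group, and this lift preserves $S^\pm$ if $n$ is even. Up to sign, $\rho$ acts by conjugation with an operator that interchanges $S^+$ and $S^-$. Together with (1), this proves (4).
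\end{proof}

\subsection{Reduction to characteristic two}

\begin{proposition}\label{prop:reduction}
Suppose that Theorem~\ref{thmA} holds over $\overline{\F}_2$. Then it holds over every commutative ring $\k$, and $\k[V^d]^G=\Z[V^d]^G\ot\k$ for $G=\O(V)$ and $G=\SO(V)$.
\end{proposition}

\begin{proof}
Over $\overline{\F}_\ell$ with $\ell$ odd, the $\O(V)$-invariants form the algebra $P$, and the $\SO(V)$-invariants are generated as a $P$-module by $1$ and the determinants \cite{DP,Richman}. By Lemma~\ref{lem:traces}, Theorem~\ref{thmA} therefore holds over $\overline{\F}_\ell$ for every prime $\ell$, and hence over $\F_\ell$.

Let $M$ be a homogeneous component of $\Z[V^d]$, and let $N\subset M^G$ be the corresponding component of the right-hand side in Theorem~\ref{thmA}. The module $M^G$ is the kernel of the map $\partial:M\to M\ot\Z[G]$ given by the coaction minus the trivial coaction. The target is torsion-free, so $M^G$ is a direct summand of $M$. For each prime $\ell$, the image of $N$ in $M\ot\F_\ell$ is $\ker(\partial\ot\F_\ell)$. Hence $N+\ell M^G=M^G$ for all $\ell$, which gives $N=M^G$.

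It also follows that $(M/M^G)\ot\F_\ell\to M\ot\F_\ell[G]$ is injective for all $\ell$. Thus the cokernel of $\partial$ is torsion-free, and therefore flat. Consequently $\ker(\partial\ot\k)=M^G\ot\k=N\ot\k$.
\end{proof}

\section{Vector bundles over the space of alternating forms}\label{sec:bundles}

We compute the cohomology of certain bundles on the standard desingularization of the variety of alternating forms of rank at most $2m$.

\subsection{Preliminaries}

Let $E$ be the vector space with basis $x_1,\dots,x_d$. Let $\Gr$ be the Grassmannian of $2m$-dimensional quotients of $E$, with tautological sequence
\[
0\to\cK\to E\ot\cO_{\Gr}\to\cQ\to0 .
\]
We use the same letters for the pullbacks of these bundles. Write $\nabla_\lambda$ for the Schur functor of a partition $\lambda$, so that $\nabla_{(c)}=\Sym^c$ and $\nabla_{(1^c)}=\bigwedge^c$. We recall three results.

\begin{enumerate}[(G1)]
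\item In each degree, the polynomial functor $\Sym(\bigwedge^2(-))$ has a filtration whose factors are the $\nabla_\lambda$ of that degree such that all columns of $\lambda$ have even length, each occurring once \cite{DP,Boffi}.
\item For a connected reductive group, modules with a good filtration have no higher cohomology. They are closed under tensor products and under cokernels of injections, and the factors of a good filtration are determined by the character \cite[II.4]{Jantzen}.
\item Let $\Fl$ be the variety of complete flags of quotients $E=Q_d\to\dots\to Q_0=0$. For $\nu\in\Z^d$, put $\cL(\nu)=\bigotimes_i\ker(Q_i\to Q_{i-1})^{\ot\nu_i}$. If $\nu$ is a partition, then $H^0(\cL(\nu))=\nabla_\nu E$ and the higher cohomology vanishes. For partitions $\nu,\nu'$, the multiplication $\nabla_\nu E\ot\nabla_{\nu'}E\to\nabla_{\nu+\nu'}E$ is surjective \cite[II.4.5, II.14.20]{Jantzen}.
\end{enumerate}

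Let $\lambda=(\lambda_1,\dots,\lambda_{2m})$ and $\mu=(\mu_1,\dots,\mu_{d-2m})$ be partitions. Applying (G3) to the fibres of $\Fl\to\Gr$, we get
\begin{equation}\label{eq:flag}
H^i(\Gr,\nabla_\lambda\cQ\ot\nabla_\mu\cK)=H^i(\Fl,\cL(\lambda,\mu)).
\end{equation}

\begin{lemma}\label{lem:acyclic}
If $\lambda_{2m-1}=\lambda_{2m}$ and $\mu_1-\lambda_{2m}\in\{1,2\}$, then the groups \eqref{eq:flag} vanish for all $i\ge0$.
\end{lemma}

\begin{proof}
Consider the projection of $\Fl$ that forgets $Q_{2m-1}$ and $Q_{2m}$. A fibre is the flag variety of the three-dimensional space $W=\ker(Q_{2m+1}\to Q_{2m-2})$. It is a $\mathbb P^1$-bundle over the plane of lines $\ker(Q_{2m+1}\to Q_{2m})$ in $W$. The restriction of $\cL(\lambda,\mu)$ to the fibre is the pullback of $\cO(-1)$ or $\cO(-2)$ from this plane, and so has no cohomology.
\end{proof}

\subsection{The vanishing theorem}

Put $\cS=\Sym(\bigwedge^2\cQ)$ and $Y=\Spec_{\Gr}\cS$. A point of $Y$ is a pair $(K,b)$, where $K\subset E$ has codimension $2m$ and $b$ is an alternating form on $E/K$. The ring $\k[b]=\Sym(\bigwedge^2E)$ of polynomials in the $b_{ij}=b(x_i,x_j)$ maps to $H^0(Y,\cO_Y)$.

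The Pfaffian of $b$ is an injection $\Pf:\det\cQ\to\cO_Y$. It identifies $\det\cQ$ with the ideal of the divisor $D\subset Y$ where $b$ is degenerate on $E/K$.

\begin{proposition}\label{prop:vanishing}
Let $\mu$ be a partition with at most $d-2m$ parts such that $c=\mu_1\le2$. Then $H^i(Y,\nabla_\mu\cK)=0$ for $i>0$. The $\k[b]$-module $H^0(Y,\nabla_\mu\cK)$ is generated by the image under $\Pf^c$ of
\[
H^0(\Gr,(\det\cQ)^{\ot c}\ot\nabla_\mu\cK)=\nabla_{(c^{2m},\mu)}E .
\]
\end{proposition}

\begin{proof}
We have $H^i(Y,\nabla_\mu\cK)=H^i(\Gr,\cS\ot\nabla_\mu\cK)$. The injection $\Pf^c:(\det\cQ)^{\ot c}\ot\cS\to\cS$ is associated with an injection of $\GL_{2m}$-modules. By (G1) and (G2), its cokernel is filtered by bundles $\nabla_\lambda\cQ$ with $0\le\lambda_{2m-1}=\lambda_{2m}<c$. By Lemma~\ref{lem:acyclic}, $\Pf^c$ therefore induces isomorphisms
\[
H^i(\Gr,\cS\ot(\det\cQ)^{\ot c}\ot\nabla_\mu\cK)\cong H^i(Y,\nabla_\mu\cK).
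\]
Filter $\cS$ by (G1). The weights that appear in \eqref{eq:flag} are now the partitions $\lambda+(c^{2m},\mu)$, so the higher cohomology vanishes by (G3).

The filtration (G1) is natural with respect to $E\to\cQ$. Hence the map
\[
\k[b]\ot\nabla_{(c^{2m},\mu)}E\to H^0(\Gr,\cS\ot(\det\cQ)^{\ot c}\ot\nabla_\mu\cK)
\]
respects the filtrations. On the factor indexed by a partition $\lambda$ with at most $2m$ parts, it is the multiplication $\nabla_\lambda E\ot\nabla_{(c^{2m},\mu)}E\to\nabla_{\lambda+(c^{2m},\mu)}E$. By (G3), it is surjective.
\end{proof}

For $I\subset[d]$, let $\bar x_I\in\bigwedge E$ be the exterior product of the $x_i$, $i\in I$. For $|I|=2m+s$, put
\[
\sigma_I=\sum_{J\subset I,\ |J|=2m}\Pf_J\,\bar x_{I\sm J}\ \in\ {\textstyle\bigwedge^s}E\ot\k[b].
\]
On $Y$, this is the image of $\bar x_I$ under the canonical surjection $\bigwedge^{2m+s}E\to\det\cQ\ot\bigwedge^s\cK$ followed by $\Pf$. In particular, it is a section of $\bigwedge^s\cK$.

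\begin{corollary}\label{cor:sections}
We have the following.
\begin{enumerate}
\item $H^i(Y,\bigwedge^a\cK\ot\bigwedge^s\cK)=0$ for $i>0$ and $a,s\ge0$.
\item The map $\k[b]\to H^0(Y,\cO_Y)$ is surjective. For $s\ge1$, the $\k[b]$-module $H^0(Y,\bigwedge^s\cK)$ is generated by the $\sigma_I$ with $|I|=2m+s$.
\item Let $s\ge1$, and let $\Delta:\bigwedge^{s+1}\cK\to\cK\ot\bigwedge^s\cK$ be the comultiplication. The $\k[b]$-module $H^0(Y,\cK\ot\bigwedge^s\cK)$ is generated by the $\Delta\sigma_I$ with $|I|=2m+s+1$, together with the $\sigma_I\ot\sigma_{I'}$ with $|I|=2m+1$ and $|I'|=2m+s$.
\end{enumerate}
\end{corollary}

\begin{proof}
By (G2) and Pieri's rule, $\bigwedge^a\cK\ot\bigwedge^s\cK$ is filtered by bundles $\nabla_\mu\cK$ with $\mu_1\le2$. This gives (1). Part (2) is the case $\mu=(1^s)$ of Proposition~\ref{prop:vanishing}. For (3), use the exact sequence
\[
0\to{\textstyle\bigwedge^{s+1}}\cK\xrightarrow{\Delta}\cK\ot{\textstyle\bigwedge^s}\cK\to\nabla_{(2,1^{s-1})}\cK\to0 .
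\]
The sections of the last term are generated by $\nabla_{(2^{2m+1},1^{s-1})}E$. By (G3), this space is the image of $\bigwedge^{2m+1}E\ot\bigwedge^{2m+s}E$ under multiplication. So the images of the $\sigma_I\ot\sigma_{I'}$ generate these sections, and (3) follows from (2).
\end{proof}

\section{A central subalgebra of the Clifford algebra}\label{sec:Z}

We construct two smooth varieties $Z_0\subset Z$ and determine their regular functions. No group action is involved in this section.

\subsection{Contraction operators}

Let $(M,q)$ be a free quadratic module over a commutative $\F_2$-algebra. Its polar form $b$ is alternating. For $u_1,\dots,u_s\in M$ and $a\ge0$, put
\begin{equation}\label{eq:kappa}
\kappa_a(u_1\cdots u_s)=\sum_{J\subset[s],\ |J|=2a}\Pf\bigl(b(u_i,u_j)\bigr)_{i,j\in J}\ \prod_{i\notin J}u_i ,
\end{equation}
where the last product is taken in increasing order.

\begin{lemma}\label{lem:kappa}
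Formula \eqref{eq:kappa} defines a linear operator on $\Cl(M)$, natural in $(M,q)$. It has the following properties.
\begin{enumerate}
\item $\kappa_a\kappa_c=\binom{a+c}{a}\kappa_{a+c}$.
\item If $b(r,M)=0$, then $r$ is central in $\Cl(M)$ and $\kappa_a(rw)=r\kappa_a(w)$.
\item If $M=V_{2m+1}$, then $\gamma(\kappa_mw)=\tr(\gamma(w))\id_S$ for all $w\in\Cl(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The formula defines an operator on the tensor algebra. Apply it to a word with two equal adjacent letters $u,u$. The terms in which $J$ contains both positions vanish, since the alternating matrix has two equal rows. The terms in which $J$ contains exactly one of them cancel in pairs. The remaining terms still contain the factor $uu$. It follows that the ideal generated by the elements $uu-q(u)$ is preserved.

In characteristic $2$, a Pfaffian is a sum over perfect matchings without signs. Choosing $a$ of the $a+c$ pairs of a matching gives (1). Part (2) is immediate.

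In (3), we have $\gamma(e_0)=1$ and $b(e_0,M)=0$. By (2), we may assume that $w$ is a product of distinct vectors among $e_1,f_1,\dots,e_m,f_m$. If there are fewer than $2m$ factors, then both sides vanish, by Lemma~\ref{lem:traces}. If there are $2m$, then both sides are $\id_S$.
\end{proof}

\subsection{The varieties $Z$ and $Z_0$}\label{sec:defZ}

A quadratic form on $E$ is determined by its polar form and the values $q_i=q(x_i)$. Thus $Y'=Y\times\mathbb A^d$ is the variety of pairs $(K,q)$, where $q$ is a quadratic form on $E$ and $K$ lies in the radical of its polar form. For a bundle $\mathcal E$ on $Y$,
\[
H^i(Y',\mathcal E)=H^i(Y,\mathcal E)\ot\k[q_1,\dots,q_d].
\]

Let $\cC$ be the sheaf of Clifford algebras of the tautological form $q$ on $E\ot\cO_{Y'}$. Let $\cA\subset\cC$ be the subalgebra generated by $\cK$. It is central by Lemma~\ref{lem:kappa}(2). The filtration of $\cC$ by length, with graded pieces $\bigwedge^sE\ot\cO_{Y'}$, induces a finite filtration of $\cA$ with
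\[
\cA_{\le s}/\cA_{\le s-1}={\textstyle\bigwedge^s}\cK .
\]
We call the image of a section in this quotient its \emph{symbol}.

Define $Z=\Spec_{Y'}\cA$. A point of $Z$ with values in a $\k$-algebra $A$ is a triple $(K,q,z)$, where $(K,q)\in Y'(A)$ and $z:K\to A$ is a linear form such that
\[
z(r)^2=q(r)\qquad\text{for all }r\in K.
\]
Let $Z_0\subset Z$ be the subscheme defined by $z=0$.

Over a standard chart of $\Gr$, choose a basis $r_1,\dots,r_{d-2m}$ of $\cK$ and complete it by $u_1,\dots,u_{2m}$ to a basis of $E$. The functions
\begin{equation}\label{eq:coordinates}
b(u_i,u_j)\ \ (i<j),\qquad q(u_i),\qquad z(r_j)
\end{equation}
identify the part of $Z$ over this chart with the product of the chart and an affine space. Hence $Z$ and $Z_0$ are smooth and irreducible, and $Z_0$ is the zero scheme of a regular section of $\cK^*$. Since the generic Pfaffian is irreducible, the inverse images of $D$ in $Z$ and $Z_0$ are reduced divisors. We denote their complements by $Z^\circ$ and $Z_0^\circ$.

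\subsection{Functions on $Z$}

For $|I|\ge2m$, define a section of $\cC$ by
\[
\tau_I=\kappa_m(x_I)=\sum_{J\subset I,\ |J|=2m}\Pf_J\,x_{I\sm J}.
\]

\begin{proposition}\label{prop:Z}
For $|I|=2m+s$, the section $\tau_I$ lies in $\cA_{\le s}$ and has symbol $\sigma_I$. The $\tP$-module $H^0(Z,\cO_Z)=H^0(Y',\cA)$ is generated by $1$ and the $\tau_I$ with $|I|>2m$.
\end{proposition}

\begin{proof}
Locally, $\cC$ is spanned over $\cA$ by the increasing products of $u_1,\dots,u_{2m}$. The operator $\kappa_m$ is $\cA$-linear by Lemma~\ref{lem:kappa}(2), and it sends each of these products to a scalar. Hence $\kappa_m(\cC)\subset\cA$. The assertions on length and symbol can be read off from the formula for $\tau_I$.

The symbol of a global section of $\cA_{\le s}$ lies in $H^0(Y',\bigwedge^s\cK)$. By Corollary~\ref{cor:sections}(2), it is a $\tP$-linear combination of the $\sigma_I$ if $s\ge1$, and it comes from $\tP$ if $s=0$. We conclude by induction on $s$.
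\end{proof}

\subsection{Functions on $Z_0$}

\begin{proposition}\label{prop:Z0}
The restriction map $H^0(Z,\cO_Z)\to H^0(Z_0,\cO_{Z_0})$ is surjective. Its kernel is the ideal generated by the $\tau_I$ with $|I|$ odd.
\end{proposition}

\begin{proof}
The section $z$ gives a finite Koszul resolution on $Z$:
\[
\cdots\to{\textstyle\bigwedge^2}\cK\to\cK\xrightarrow{\ z\ }\cO_Z\to\cO_{Z_0}\to0 .
\]
We have $H^i(Z,\bigwedge^a\cK)=H^i(Y',\bigwedge^a\cK\ot\cA)$. This vanishes for $i>0$, by the filtration of $\cA$ and Corollary~\ref{cor:sections}(1). So the resolution remains exact on global sections. This proves the surjectivity. It also shows that the kernel is the image of $H^0(Y',\cK\ot\cA)$ under the multiplication $z:\cK\ot\cA\to\cA$.

For $|I|>2m$, consider the section
\[
\theta_I=\sum_{i\in I}x_i\ot\tau_{I\sm i}
\]
of $E\ot\cA$. For $x\in E$ and $L\subset[d]$ we have $[x,x_L]=\sum_{i\in L}b(x,x_i)x_{L\sm i}$. Since $\tau_I$ is central, it follows that
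\[
\sum_{i\in I}b(x,x_i)\tau_{I\sm i}=[x,\tau_I]=0 .
\]
Away from $D$, the bundle $\cK$ is the whole radical of $b$. So the image of $\theta_I$ in the locally free sheaf $\cQ\ot\cA$ vanishes on a dense open set, and $\theta_I$ is a section of $\cK\ot\cA$.

The symbol of $\theta_I$ is $\Delta\sigma_I$. If $|I|=2m+1$, then $\theta_I=\sigma_I\ot1$, and the symbol of $\theta_I\tau_{I'}$ is $\sigma_I\ot\sigma_{I'}$. By Corollary~\ref{cor:sections}(2), (3) and induction on the filtration, the $\theta_I$ generate $H^0(Y',\cK\ot\cA)$ as a module over $H^0(Y',\cA)$.

It remains to compute $z(\theta_I)$. The Clifford relations give
\[
\sum_{i\in L}x_i\,x_{L\sm i}=|L|\,x_L+\kappa_1(x_L).
\]
Multiply this identity for $L=I\sm J$ by $\Pf_J$, and sum over the $J\subset I$ with $|J|=2m$. We obtain
\[
z(\theta_I)=|I|\,\tau_I+\kappa_1\kappa_m(x_I)=|I|\,\tau_I+(m+1)\kappa_{m+1}(x_I).
\]
The last term vanishes because $b$ has rank at most $2m$. Thus $z(\theta_I)$ equals $\tau_I$ if $|I|$ is odd, and $0$ if $|I|$ is even.
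\end{proof}

\section{The first fundamental theorem}\label{sec:FFT}

We identify the functions on $Z$ and $Z_0$ with orthogonal invariants, and then pass from $\O(V_{2m})$ to $\SO(V_{2m})$.

\subsection{The quotient maps}

The radical of the polar form of $V_{2m+1}$ is the line $\k e_0$. The group $\SO(V_{2m+1})$ acts on this line through $\mu_2$, and hence trivially, since it is reduced. As $\O(V_{2m+1})=\SO(V_{2m+1})\times\mu_2$, the stabilizer of $e_0$ in $\O(V_{2m+1})$ is exactly $\SO(V_{2m+1})$.

Let $X=\Hom(E,V_{2m+1})=V_{2m+1}^d$ and $X_0=\Hom(E,V_{2m})\subset X$. Let $X^\circ\subset X$ be the dense open set of those $\varphi$ for which $\bar\varphi:E\to V_{2m+1}/\k e_0$ is surjective. Put $X_0^\circ=X_0\cap X^\circ$. Define
\[
\pi:X^\circ\to Z^\circ,\qquad\pi(\varphi)=(\ker\bar\varphi,\ q\circ\varphi,\ z),
\]
where $\varphi(r)=z(r)e_0$ for $r\in\ker\bar\varphi$. It restricts to a morphism $\pi_0:X_0^\circ\to Z_0^\circ$.

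\begin{lemma}\label{lem:quotient}
The morphism $\pi$ is a quotient by $\SO(V_{2m+1})$, and $\pi_0$ is a quotient by $\O(V_{2m})$, in the sense of fppf sheaves. Moreover, $\pi^*\tau_I=t_I$.
\end{lemma}

\begin{proof}
Both morphisms are invariant. Let $(K,q',z)$ be a point of $Z^\circ$ with values in $A$. After Zariski localization, $K$ is free and has a complement with a symplectic basis $u_1,u_1',\dots,u_m,u_m'$. After a finite free extension of $A$, we can write $q'(u_a)=\zeta_a^2$ and $q'(u_a')=\zeta_a'^2$. Put
\[
\varphi(u_a)=e_a+\zeta_ae_0,\qquad\varphi(u_a')=f_a+\zeta_a'e_0,\qquad\varphi(r)=z(r)e_0\quad(r\in K).
\]
The forms $q\circ\varphi$ and $q'$ have the same polar form and agree on a basis. So $\pi(\varphi)=(K,q',z)$, and $\pi$ is locally surjective.

For any $\varphi\in X^\circ(A)$ lying over $(K,q',z)$, the map
\[
(E\ot A)\oplus A\to V_{2m+1}\ot A,\qquad(x,c)\mapsto\varphi(x)+ce_0,
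\]
is surjective with kernel $\{(r,z(r)):r\in K\}$. It pulls $q$ back to $q'(x)+c^2$. Two such points therefore differ by a unique isometry fixing $e_0$, that is, by a unique element of $\SO(V_{2m+1})(A)$. This proves the assertion on $\pi$.

A point of $Z_0^\circ$ is a quotient of $E$ of rank $2m$ with a nonsingular quadratic form. Its inverse image under $\pi_0$ is the sheaf of isometries from this quotient to $V_{2m}$. Such isometries exist fppf locally \cite[Appendix C]{Conrad}, and they form a torsor under $\O(V_{2m})$.

Finally, $\varphi$ induces a homomorphism $\Cl(E,q\circ\varphi)\to\Cl(V_{2m+1})\to\End(S)$. It sends $r\in K$ to the scalar $z(r)$. Hence it sends a section of $\cA$ to the value of that section at $\pi(\varphi)$. By Lemma~\ref{lem:kappa}(3), it sends $\kappa_m(x_I)$ to the scalar $t_I(\varphi)$.
\end{proof}

\begin{lemma}\label{lem:extension}
Every regular function on $Z^\circ$ extends to $Z$, and every regular function on $Z_0^\circ$ extends to $Z_0$.
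\end{lemma}

\begin{proof}
Let $D'$ be the inverse image of $D$ in $Z$ or in $Z_0$. A function with a pole of order $j\ge1$ along $D'$ gives a nonzero section of $(\det\cQ)^{-j}$ on $D'$. We show that any such section vanishes at every closed point $(K,q,z)$ of $D'$. This suffices, since $D'$ is reduced.

The radical $L$ of the polar form of $q$ has dimension at least $d-2m+2$. As $\k$ is perfect, $q|_L=\ell^2$ for a linear form $\ell$ on $L$, and $z=\ell|_K$. Put $L'=L$ in the case of $Z$, and $L'=\ker\ell$ in the case of $Z_0$. In both cases $0\ne K\subsetneq L'$. The map $K'\mapsto(K',q,\ell|_{K'})$ embeds the Grassmannian of $(d-2m)$-dimensional subspaces of $L'$ into $D'$, and its image contains the given point. This Grassmannian has positive dimension and $\det\cQ$ is ample on it. So every section of $(\det\cQ)^{-j}$ vanishes on it.
\end{proof}

\begin{theorem}\label{thm:identification}
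Pullback gives isomorphisms of algebras
\[
H^0(Z,\cO_Z)\cong\k[X]^{\SO(V_{2m+1})},\qquad H^0(Z_0,\cO_{Z_0})\cong\k[X_0]^{\O(V_{2m})},
\]
under which $\tau_I$ corresponds to $t_I$.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:quotient} and~\ref{lem:extension}, pullback identifies the functions on $Z$ with the invariant functions on $X^\circ$, and those on $Z_0$ with the invariant functions on $X_0^\circ$. By Propositions~\ref{prop:Z} and~\ref{prop:Z0}, these algebras are generated by $q_i$, $b_{ij}$ and $t_I$. Their elements therefore extend to $X$ and $X_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}

By Proposition~\ref{prop:reduction}, it is enough to treat our present field $\k$.

Part (2) follows from Theorem~\ref{thm:identification} and Proposition~\ref{prop:Z}. Taking $\mu_2$-invariants, that is, the part of even degree, gives (1) for $n=2m+1$. For $n=2m$, part (1) follows in the same way from Proposition~\ref{prop:Z0}, since the odd traces vanish on $X_0$.

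To prove (3), let $N$ be its right-hand side. By (1) and Lemma~\ref{lem:traces}(3), $N$ contains $\k[X_0]^{\O(V)}$. Consider the $P$-linear map
\[
\nu:\k[X_0]^{\SO(V)}\to\k[X_0]^{\O(V)},\qquad\nu(f)=f+f\circ\rho .
\]
Its kernel is $\k[X_0]^{\O(V)}$, and $\nu(t_I^+)=t_I$. It suffices to show that every element $\nu(f)$ lies in $\nu(N)$. By (1), after changing $f$ by an element of $N$, we may assume that $\nu(f)$ is the image of a polynomial $h\in\tP$.

The function $\nu(f)$ vanishes on the tuples fixed by $\rho$. These are the tuples in the span of $e_1+f_1,e_2,f_2,\dots,e_m,f_m$. Every alternating matrix $(b_{ij})$ of rank at most $2m-2$ is realized by such a tuple. Adding multiples of $e_1+f_1$ to its vectors does not change the $b_{ij}$, and it changes the $q_i$ arbitrarily. So $h$ vanishes whenever $(b_{ij})$ has rank at most $2m-2$.

The ideal of this locus is generated by the $\Pf_J$ with $|J|=2m$ \cite[\S6]{DP}. Since $\Pf_J=t_J=\nu(t_J^+)$, we get $\nu(f)\in\nu(N)$. This completes the proof of Theorem~\ref{thmA}.\qed

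\section{The second fundamental theorem}\label{sec:SFT}

The relations among the $t_I$ are controlled by those among their symbols. We compute the latter by means of the symplectic group.

\subsection{Symplectic covariants}

Let $U$ be a symplectic space of dimension $2m$, with form $\omega$. Put $R=\k[U^d]=\k[\Hom(E,U)]$, and write $b_{ij}=\omega(v_i,v_j)\in R$. By the fundamental theorems for the symplectic group \cite[\S6]{DP},
\[
\Pi:=\k[b]/(\Pf_J:|J|=2m+2)\cong R^{\Sp(U)} .
\]
This is the coordinate ring of the variety of alternating forms of rank at most $2m$. By Corollary~\ref{cor:sections}(2), it is also $H^0(Y,\cO_Y)$.

The symmetric powers of $U^*$ are induced modules for $\Sp(U)$, and the exterior powers are tilting modules \cite{AR}. By (G2), tensor products of such modules have good filtrations. In particular, a finite left resolution by direct sums of these tensor products remains exact after taking $\Sp(U)$-invariants.

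Let $\omega^{(a)}\in\bigwedge^{2a}U^*$ be the divided power of $\omega$. Its value on $2a$ vectors is the Pfaffian of their Gram matrix.

\begin{lemma}\label{lem:covariants}
The $\Pi$-algebra $(\bigwedge U^*\ot R)^{\Sp(U)}$ is generated by the linear forms $\omega(v_i,-)$, $i\in[d]$, and the elements $\omega^{(a)}$, $a\ge1$.
\end{lemma}

\begin{proof}
By the Howe duality of Adamovich and Rybnikov \cite{AR}, the $\Sp(U)$-invariants of a tensor power of the algebra $\bigwedge U^*$ are generated by the divided powers of the quadratic elements obtained by placing $\omega$ in one tensor factor or across two of them. In particular, the invariants of $\bigwedge^jU^*\ot(U^*)^{\ot N}$ are spanned by products of one element $\omega^{(a)}$ in the first factor with copies of $\omega$ joining distinct factors.

The cobar complex of the exterior coalgebra gives an exact sequence
\[
0\to{\textstyle\bigwedge^c}U^*\to\cdots\to(U^*)^{\ot c}\to\Sym^cU^*\to0 ,
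\]
in which all terms but the last are sums of tensor products of exterior powers. Tensoring these sequences, we see that
\[
{\textstyle\bigwedge^j}U^*\ot(U^*)^{\ot(c_1+\dots+c_d)}\to{\textstyle\bigwedge^j}U^*\ot\Sym^{c_1}U^*\ot\dots\ot\Sym^{c_d}U^*
\]
is surjective on invariants. It sends the spanning elements above to products of $\omega^{(a)}$, the $\omega(v_i,-)$ and the $b_{ij}$.
\end{proof}

\subsection{Relations among the symbols}

\begin{proposition}\label{prop:syzygies}
Let $1\le s\le d-2m$. The kernel of the $\Pi$-linear map
\[
\sigma:{\textstyle\bigwedge^{2m+s}}E\ot\Pi\to{\textstyle\bigwedge^s}E\ot\Pi,\qquad\bar x_I\mapsto\sigma_I,
\]
is generated by the elements
\begin{align*}
&\sum_{j\in I}b_{ij}\,\bar x_{I\sm j}&&(i\in[d],\ |I|=2m+s+1),\\
&\sum_{J\subset I,\ |J|=2a}\Pf_J\,\bar x_{I\sm J}&&(a\ge1,\ |I|=2m+s+2a).
\end{align*}
\end{proposition}

\begin{proof}
Put $M_j=\bigwedge^jE\ot R$. The algebra $\Lambda=\bigwedge U^*$ acts on $M=\bigoplus_jM_j$ by contraction through the generic map $E\ot R\to U\ot R$. The action of the top form $\omega^{(m)}$ is a map $\sigma_R:M_{2m+s}\to M_s$, whose restriction to $\Sp(U)$-invariants is $\sigma$. Write $\Gamma^j$ for divided powers. The sequence
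\[
\cdots\to\Gamma^2U^*\ot M_{2m+s+2}\to U^*\ot M_{2m+s+1}\to M_{2m+s}\xrightarrow{\sigma_R}M_s
\]
is part of the $s$th complex of the Eagon--Northcott family of a generic matrix. Hence it is exact \cite[Theorem A2.10]{Eisenbud}.

Its terms up to $M_{2m+s}$ form one graded strand of the complex that computes $\Tor^\Lambda(\k,M)$ from the minimal resolution of $\k$. In this strand the higher $\Tor$ groups therefore vanish, and $\Tor_0$ is the image of $\sigma_R$. Computing the same groups by the reduced bar resolution, as in \cite{BR}, we obtain an exact sequence of $\Sp(U)$-modules
\[
\cdots\to\bigoplus_{j\ge1}{\textstyle\bigwedge^j}U^*\ot M_{2m+s+j}\to M_{2m+s}\to\operatorname{im}\sigma_R\to0 .
\]
Its term in homological degree $i$ is the sum of the modules
\[
{\textstyle\bigwedge^{j_1}}U^*\ot\dots\ot{\textstyle\bigwedge^{j_i}}U^*\ot M_{2m+s+j_1+\dots+j_i},\qquad j_1,\dots,j_i\ge1 .
\]
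The sequence is finite, since $M_j=0$ for $j>d$. It therefore stays exact after taking invariants.

So $\ker\sigma$ is spanned by contractions of elements of $\bigwedge E$ with elements of $(\bigwedge^jU^*\ot R)^{\Sp(U)}$, $j\ge1$. By Lemma~\ref{lem:covariants}, it is generated by contractions with the $\omega(v_i,-)$ and the $\omega^{(a)}$. These are the elements in the statement.
\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}

All the generators and relations are defined over $\F_2$, so we may work over our algebraically closed field.

We first check that the relations hold. The image of (R1) is the trace of the commutator $[x_i,x_I]$. The image of (R2) is the trace of $\kappa_a(x_I)$. It vanishes by Lemma~\ref{lem:kappa}(1), (3), because $\kappa_{m+a}=0$ when $b$ has rank at most $2m$. By Lemma~\ref{lem:kappa}(3), $\kappa_m(x_I)$ acts on $S$ as the scalar $t_I$. Taking the trace of $\kappa_m(x_I)x_{I'}$ gives (R3).

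Let $A$ be the quotient of $\tP[T_I:|I|>2m]$ by (R1)--(R3). For $|I|=2m+1$ and $i\notin I$, the element (R1) is $\Pf_{I\cup\{i\}}$. So $A$ is an algebra over $\Pi[q]=\Pi[q_1,\dots,q_d]$. By (R3), every element of $A$ has the form
\[
f=h+\sum_{2m<|I|\le2m+s}h_IT_I,\qquad h,h_I\in\Pi[q],
\]
for some $s\le d-2m$. Suppose that $f$ maps to zero. By Theorem~\ref{thm:identification}, we then have $h+\sum h_I\tau_I=0$ in $H^0(Y',\cA)$.

If $s\ge1$, then taking symbols gives $\sum_{|I|=2m+s}h_I\sigma_I=0$. By Proposition~\ref{prop:syzygies}, the sum $\sum_{|I|=2m+s}h_IT_I$ is a combination of (R1) and (R2), and so vanishes in $A$. By induction we reach $s=0$, and then $h=0$ in $H^0(Y',\cO_{Y'})=\Pi[q]$. This proves (1).

Part (2) follows from Theorem~\ref{thm:identification} and Proposition~\ref{prop:Z0}.

The elements (R1)--(R3) lie in the square of the ideal generated by the variables. This remains true after the $T_I$ with $|I|$ odd are set to zero. Hence the generators are minimal for $\SO(V_{2m+1})$ and for $\O(V_{2m})$. The generators for $\O(V_{2m+1})$ are a subset of those for $\SO(V_{2m+1})$, so none of them is a polynomial in the others. This proves (3).\qed

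\begin{example}
Let $n=d=3$. The only new generator is $t_{123}$, which is the determinant. The relations (R1) vanish identically, there are no relations (R2), and (R3) reads
\[
t_{123}^2=q_1b_{23}^2+q_2b_{13}^2+q_3b_{12}^2+b_{12}b_{13}b_{23}.
\]
The right-hand side is the half-discriminant of a ternary quadratic form, reduced modulo $2$.
\end{example}

\section{Applications to tensor spaces}\label{sec:tensor}

We return to an arbitrary commutative ring $\k$, and take the multilinear part of Theorem~\ref{thmA}.

\subsection{Diagrams with a vertex}

Let $V=V_{2m}$. The functor $F^V$ sends the object $p$ of $B=B^{\k,2m}$ to $V^{\ot p}$. It sends the crossing to the flip, the generator $2\to0$ to $b$, and the generator $0\to2$ to $\sum_a(e_a\ot f_a+f_a\ot e_a)$; see \cite{LZ,HK}.

Put $N=p+p'$. Sending $f$ to the function
\[
(v_1,\dots,v_N)\mapsto b^{\ot p'}\bigl(f(v_1\ot\dots\ot v_p),\,v_{p+1}\ot\dots\ot v_N\bigr)
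\]
identifies $\Hom_{\O(V)}(V^{\ot p},V^{\ot p'})$ with the part of multidegree $(1,\dots,1)$ in $\k[V^N]^{\O(V)}$. The image of a Brauer diagram corresponds to the product of the $b_{ij}$ over its arcs.

Formally, a Brauer diagram with a vertex is a subset $I\subset[N]$ of even cardinality greater than $2m$, together with a perfect matching of $[N]\sm I$. By definition, it acts as the map corresponding to $t_I\prod b_{ij}$, where the product runs over the pairs of the matching.

\subsection{Proof of Theorem~\ref{thmC}}

The multilinear elements of $P$ are spanned by products over perfect matchings of $[N]$. Those of $Pt_I$ are spanned by the products of $t_I$ with perfect matchings of $[N]\sm I$. The spanning statement in (1) thus follows from Theorem~\ref{thmA}(1). The rest of (1) follows from Proposition~\ref{prop:reduction}.

If $N\le2m$, then there are no diagrams with a vertex. If $2$ is invertible, then $t_I=2^{m-|I|/2}\Pf_I$ is a combination of matchings. In both cases $F^V$ is surjective.

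Otherwise, $N\ge2m+2\ge4$, and $\k$ has a residue field of characteristic $2$. By (1), surjectivity over $\k$ would imply surjectivity over this field. There the function $t_{[N]}$ is not a polynomial in the $b_{ij}$, by Theorem~\ref{thmB}(3). This proves (2).\qed

\begin{remark}
By Theorem~\ref{thmA}(3), the same argument shows that $\Hom_{\SO(V)}(V^{\ot p},V^{\ot p'})$ is spanned by diagrams with at most one vertex. The vertex is now evaluated by $t_I^+$, and $|I|=2m$ is allowed.
\end{remark}

\begin{remark}
The spaces $(V^{\ot N})^{\O(V)}$, $N\ge0$, form a module over the upward Brauer category $B^+$ of \cite{SS,HK}. If $2$ is invertible, then this module is generated in degree $0$. Over a field of characteristic $2$, Theorems~\ref{thmA} and~\ref{thmB}(3) show that it has exactly one minimal generator in each of the degrees $0,\,2m+2,\,2m+4,\dots$, and no others.
\end{remark}

\end{document}
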